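\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\eps}{\varepsilon}

\title{Limit shape universality and abelian sandpiles\\ on graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine on which graphs of bounded degree the divisible sandpile, internal diffusion-limited aggregation (IDLA), rotor-router aggregation and the abelian sandpile have the same limit shape, where shapes are compared by the volume of their symmetric difference. The first three models agree if and only if the divisible sandpile clusters have negligible boundary. The abelian sandpile with the same number of particles agrees with them if and only if, in addition, these clusters contain a negligible number of independent cycles. We then prove a shape theorem for the abelian sandpile that allows any number of cycles. Started from a uniformly random superstable background, it has the shape of a divisible sandpile whose capacity is given explicitly by loop-erased random walk, provided that the clusters of the latter have negligible boundary. On $\Z^d$ this shape is a Euclidean ball, and on $\Z^2$ it is a disc of area $4n/5$.
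\end{abstract}

\textbf{2020 Mathematics Subject Classification.} 60K35, 82C24, 31C20, 05C81.\\
\textbf{Keywords.} limit shape, universality, abelian sandpile, divisible sandpile, internal DLA, rotor-router aggregation, uniform spanning forest, looping constant.

\section{Introduction}

The abelian sandpile of Bak, Tang and Wiesenfeld \cite{BTW87} and Dhar \cite{D90} is one of four classical rules for spreading $n$ particles from a vertex of a graph. The other three are the divisible sandpile, internal diffusion-limited aggregation (IDLA) and rotor-router aggregation. On $\Z^d$ these three grow Euclidean balls \cite{LBG92,LP09}. The abelian sandpile has a scaling limit as well \cite{PS13}, but Kalinin \cite{K26} has recently shown that on $\Z^2$ its boundary contains straight segments.

On some other graphs all four models agree, a phenomenon known as \emph{limit shape universality}. It holds on the Sierpi\'nski gasket \cite{CK20}, and Kaiser, Sava-Huss and \"Uberbacher \cite{KSU26} established it on the comb, building on \cite{HS12}. In both cases the sandpile is analysed by explicit computations on the graph in question. Question~6.1 of \cite{KSU26} asks for necessary and sufficient conditions for universality on a general graph, and its authors suggest that loop-erased random walk should enter the answer.

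In this paper we give such conditions for all graphs of bounded degree. Throughout, $G=(V,E)$ is an infinite, connected, simple graph with degrees at most $M$, and $o\in V$ is the source. A general graph has no ambient space in which to rescale, so we compare shapes by volume, as was done for $\Z^d$ in \cite{LP08}. For sequences of finite vertex sets we write
\[
X_n\approx Y_n\quad\text{if}\quad |X_n\,\triangle\, Y_n|=o(n).
\]
Let $\partial X$ be the set of edges with exactly one endpoint in $X$, and let $e(X)$ be the number of edges with both endpoints in $X$. We call $(X_n)$ \emph{F\o lner} if $|\partial X_n|=o(n)$. With $n$ particles started at $o$, let $A_n$ and $R_n$ be the occupied sets of IDLA and of rotor-router aggregation. Let $D_n$ and $S_n$ be the sets of toppled vertices in the divisible and in the abelian sandpile. Section~\ref{sec:prelim} recalls the definitions.

\begin{theorem}\label{thm:criterion}
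For every graph $G$ of bounded degree the following hold.
\begin{enumerate}[label=(\alph*)]
\setlength\itemsep{0em}
\item (Three models) We have $A_n\approx D_n$ almost surely if and only if $(D_n)$ is F\o lner. In that case $R_n\approx D_n$ for every choice of the rotors.
\item (Four models) We have $A_n\approx R_n\approx S_n\approx D_n$ almost surely if and only if $(D_n)$ is F\o lner and $e(D_n)=n+o(n)$.
\end{enumerate}
\end{theorem}

The last condition says that $D_n$ contains only $o(n)$ independent cycles. On the comb, $D_n$ is a tree with $O(n^{1/3})$ boundary edges, so we recover the volume form of \cite[Theorem~1.2]{KSU26}. No heat kernel estimate, symmetry or growth bound is assumed. For earlier work on IDLA on classes of graphs, see \cite{BB07,DLYY13}.

When cycles are plentiful, the abelian sandpile is denser than the other models. It can then agree with them only after a change in the number of particles, as on the gasket, and the difficulty is to control its density. Our main result does this for a typical background.

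Let $\nu$ be an infinite volume limit of the stationary sandpile measures on $G$, and let $\eta$ be sampled from $\nu$. The configuration $\deg-1-\eta$ is stable and nonnegative. We call it the \emph{uniform superstable background}. In finite volume, every element of the sandpile group has exactly one superstable representative. The empty configuration represents zero, and $\deg-1-\eta$ represents a uniformly chosen element. On the comb $\nu$ is concentrated on the saturated configuration \cite[Theorem~1.1]{KSU26}, so there the uniform superstable background \emph{is} the empty one.

Let $\F$ be the wired uniform spanning forest of $G$. For an edge $e$, let $\ell(e)$ be the length of the cycle that $e$ closes in $\F$, with $\ell(e)=\infty$ if $e\in\F$ or if $e$ joins two different trees. Define the \emph{looping function}
\begin{equation}\label{eq:xi}
\xi(x)=1+\sum_{e\ni x}\E\Big[\frac1{\ell(e)}\Big].
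\end{equation}
By Wilson's algorithm, $\xi$ is a functional of loop-erased random walk. For instance, if $G$ is recurrent, then the path in $\F$ between the endpoints of $e$ is the loop-erased walk from one to the other. We write $D_n^c$ for the toppled set of the divisible sandpile in which each vertex $x$ has capacity $c(x)$, and $S_n^\sigma$ for the toppled set of the abelian sandpile $\sigma+n\delta_o$.

\begin{theorem}\label{thm:main}
(Limit shape of the abelian sandpile) Let $\eta$ be sampled from $\nu$, let $h:V\to\Z$ be deterministic with $0\le h\le\deg-1$, and put
\[
\sigma=h-\eta,\qquad c=\xi+\deg-1-h.
\]
In particular, $c=\xi$ for the uniform superstable background.
\begin{enumerate}[label=(\alph*)]
\setlength\itemsep{0em}
\item If $(D_n^c)$ is F\o lner, then $S_n^\sigma\approx D_n^c$ almost surely.
\item If $(D_n^c)$ is not F\o lner, then almost surely $(S_n^\sigma)$ is not F\o lner.
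\end{enumerate}
\end{theorem}

The hypothesis of (a) holds whenever $G$ satisfies the elliptic Harnack inequality and has a walk dimension (Proposition~\ref{prop:harnack}). This covers all bounded degree graphs quasi-isometric to $\Z^d$ \cite{De99}, Cayley graphs of polynomial growth \cite{HSC93} and Sierpi\'nski carpet graphs \cite{BB99}.

\begin{corollary}\label{cor:main}
In (a) and (b), let $\sigma$ be the uniform superstable background.
\begin{enumerate}[label=(\alph*)]
\setlength\itemsep{0em}
\item (Universality up to a change of mass) Let $(m_n)$ be a deterministic sequence. We have $A_n\approx R_n\approx D_n$ and $S_n^\sigma\approx D_{m_n}$ almost surely if and only if $(D_n)$ is F\o lner and $D_n^\xi\approx D_{m_n}$. If $G$ is vertex-transitive, then the first condition implies the second with $m_n=n/\xi$.
\item (Euclidean lattices) On $\Z^d$ with $d\geq2$, almost surely $S_n^\sigma\approx\mathcal B(n/\xi_d)$. Here $\mathcal B(t)$ is the set of lattice points in the centred Euclidean ball of volume $t$, and $\xi_d$ is the expected number of neighbours of the origin on the infinite loop-erased random walk. In particular $\xi_2=5/4$.
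\item (A round sandpile on an empty background) Sample $\eta$ from $\nu$ on $\Z^2$ and attach $\eta(x)\le3$ leaves to every $x\in\Z^2$. Almost surely, on the resulting graph,
\[
A_n\approx R_n\approx D_n\approx\widehat{\mathcal B}(8n/25)\qquad\text{and}\qquad S_n\approx\widehat{\mathcal B}(4n/17),
\]
where the hat means that the attached leaves are included.
\end{enumerate}
\end{corollary}

Part (a) confirms the suggestion of \cite{KSU26} for typical backgrounds: loop-erased random walk decides universality, through the function $\xi$. Part (b) shows that the anisotropy of the sandpile on $\Z^2$ depends on the background, and is not forced by the toppling rule. Bou-Rabee \cite{B21} proved that sandpiles on $\Z^d$ with suitable stationary ergodic backgrounds have a scaling limit. That limit is not explicit, and we know of no earlier background for which it was shown to be round. Part (c) indicates that for the empty background the suggestion cannot be taken literally, because leaves do not change the loop-erased walk.

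Two limitations should be kept in mind. The relation $\approx$ is weaker than the two-sided inclusions proved for particular graphs in the works above. Also, for the empty background we characterise universality only with equal numbers of particles, and not up to a change of mass.

The proofs avoid rescaling and homogenization. To compare two odometers, we cut along a level set of their difference. Since the flux through each level is $O(n)$, some level of bounded height has only $\eps n$ boundary edges. The class of the final sandpile on such a set is determined by the background and by the odometer on the boundary, and there are only $e^{\eps' n}$ possibilities for the set and these boundary values. For each of them the class is nearly uniform in the sandpile group, and its recurrent representative has an atypical mass with probability at most $e^{-\gamma n}$. A union bound then gives the mass absorbed by the set. The typical mass comes from Merino's theorem \cite{M97}, as in the computation of the stationary density by Levine and Peres \cite{LP14}.

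\textbf{Outline.} Section~\ref{sec:prelim} introduces the models and the results that we quote. Section~\ref{sec:levels} constructs the level sets and gives the sufficient condition for the F\o lner property. Section~\ref{sec:three} proves Theorem~\ref{thm:criterion}(a). Section~\ref{sec:mass} studies the mass of recurrent configurations, and Section~\ref{sec:shape} proves the remaining results. We end with open questions.

\section{Preliminaries}\label{sec:prelim}

\textbf{Notation.} Unless stated otherwise, $C$ denotes constants that depend only on $M$. For a finite set $U\subset V$, let $N(U)$ be the set of vertices outside $U$ with a neighbour in $U$, and let $f(U)=\sum_{x\in U}f(x)$. Thus $\deg(U)=2e(U)+|\partial U|$. The number of neighbours of $x$ in $U$ is $\deg_U(x)$, and $B(x,r)$ is the closed ball in the graph metric. The Laplacian is $\Delta f(x)=\sum_{y\sim x}(f(x)-f(y))$, so that
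\begin{equation}\label{eq:flux}
(\Delta f)(U)=\sum_{xy\in\partial U,\ x\in U}\big(f(x)-f(y)\big).
\end{equation}
Since $|\partial X|\le|\partial Y|+M|X\triangle Y|$, the relation $\approx$ preserves the F\o lner property.

\textbf{Divisible sandpile.} A \emph{capacity} is a function $c:V\to[1,2M]$. The function $c$ of Theorem~\ref{thm:main} is one, because $1\le\xi\le1+M/3$. Place mass $t>0$ at $o$, and let each vertex repeatedly share its excess over $c$ equally among its neighbours. The odometer $\varphi_t^c(x)$ is the total mass sent from $x$ along each edge. It is the least nonnegative function for which
\[
\mu_t^c:=t\delta_o-\Delta\varphi_t^c\le c;
\]
see \cite[Section~3]{LP09}, whose arguments apply to any locally finite graph. The set $D_t^c=\{\varphi_t^c>0\}$ is finite and increasing in $t$. For $t>2M$ it is connected and contains $o$. The final mass $\mu_t^c$ is nonnegative, equals $c$ on $D_t^c$, and vanishes outside $D_t^c\cup N(D_t^c)$. Hence, for $t>2M$,
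\begin{equation}\label{eq:volume}
t-2M|\partial D_t^c|\le c(D_t^c)\le t.
\end{equation}
We omit the superscript when $c\equiv1$. For constant $c$ we have $D_t^c=D_{t/c}$. By monotonicity and \eqref{eq:volume}, if $|\partial D_t^c|=o(t)$ along the integers, then the same holds along the reals.

\textbf{IDLA and rotor-router aggregation.} Let $A_0=\emptyset$. The set $A_{k+1}$ is obtained by adding to $A_k$ the first vertex outside $A_k$ that is visited by an independent simple random walk from $o$. The sets $R_k$ are defined in the same way with rotor walks. In a rotor walk, each vertex sends successive particles to its neighbours in a fixed cyclic order. The orders and their starting points are arbitrary.

\textbf{Recurrent configurations.} We refer to \cite{J18} for the facts in this paragraph. For finite $U\subset V$, let $U^*$ be the multigraph obtained by identifying $V\setminus U$ to a sink and deleting the resulting loops. A configuration $\zeta$ on $U$ with $0\le\zeta\le\deg-1$ is \emph{recurrent} if every nonempty $W\subseteq U$ contains a vertex $x$ with $\zeta(x)\geq\deg_W(x)$. Equivalently, $U$ has a \emph{burning order}, in which each $x$ has at most $\zeta(x)$ later neighbours. In particular $\zeta(U)\geq e(U)$, and restrictions of recurrent configurations are recurrent. Let $\Rec(U)$ be the set of recurrent configurations. Two integer functions on $U$ are \emph{equivalent} if they differ by $(\Delta w)|_U$ for an integer function $w$ that vanishes outside $U$. Every equivalence class contains exactly one element of $\Rec(U)$, and $|\Rec(U)|$ is the number of spanning trees of $U^*$.

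\begin{lemma}\label{lem:maxmass}
If $s:U\to\Z$ satisfies $s\le\deg-1$ and is equivalent to $\zeta\in\Rec(U)$, then $s(U)\le\zeta(U)$.
\end{lemma}
\begin{proof}
Write $s=\zeta-\Delta w$ on $U$. Suppose that $\min w<0$, and let $W\subseteq U$ be the set where the minimum is attained. For $x\in W$ we get $s(x)\geq\zeta(x)+\deg(x)-\deg_W(x)$, hence $\zeta(x)<\deg_W(x)$. This contradicts recurrence. So $w\geq0$, and $(\Delta w)(U)\geq0$ by \eqref{eq:flux}.
\end{proof}

\textbf{The infinite volume limit.} We let $\nu$ be any weak limit of the uniform measures on $\Rec(V_k)$, for finite sets $V_k$ increasing to $V$. Such limits exist by compactness, and we do not need uniqueness. Under $\nu$, the restriction of $\eta$ to every finite set is recurrent.

\textbf{The abelian sandpile.} A vertex $x$ holding at least $\deg(x)$ particles may topple, and then sends one particle to each neighbour. Negative heights are allowed. We call a background \emph{admissible} if it has the form $\sigma=h-\eta$, where $0\le h\le\deg-1$ and $\eta$ is recurrent on every finite set. The empty background is admissible, with $h=\eta=\deg-1$. Let $u_n(x)$ be the number of topplings of $x$ during the stabilization of $\sigma+n\delta_o$, and let
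\[
s_n=\sigma+n\delta_o-\Delta u_n,\qquad S_n^\sigma=\{u_n>0\}.
\]
The edge counting in the next lemma goes back to \cite{LR02,FR08}.

\begin{lemma}\label{lem:toppled}
Let $\sigma$ be admissible. Then $\sigma+n\delta_o$ stabilizes, $-M\le s_n-\sigma\le2M$, and with $S=S_n^\sigma$ the following hold.
\begin{enumerate}[label=(\alph*)]
\setlength\itemsep{0em}
\item The restriction of $s_n$ to $S$ is recurrent.
\item We have $(s_n-\sigma)(U)\geq|U|-|\partial U|$ for all $U\subseteq S$, and $(s_n-\sigma)(V\setminus S)\geq|\partial S|$. In particular $|S|\le n$.
\item For $\lambda\geq0$, the set $\{u_n>\lambda\}$ is either empty, or connected and contains $o$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider any finite sequence of legal topplings, with toppled set $S$ and resulting configuration $s$. Order $S$ by the times of the last topplings. After its last toppling, a vertex has nonnegative height and receives a particle from each later neighbour. So $s(U)\geq e(U)$ for $U\subseteq S$, and
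\[
(s-\sigma)(U)\geq2e(U)-\deg(U)+|U|=|U|-|\partial U|.
\]
Every edge of $\partial S$ has carried a particle out of $S$, and $(s-\sigma)(V)=n$. Thus $|S|\le n$. Now topple in an order that eventually treats every unstable vertex. If this never ended, then some vertex would topple infinitely often, and hence all vertices would, which is impossible. This proves stabilization, (a) and (b). The bounds on $s_n-\sigma$ follow because $|\sigma|\le M$, $s_n\le M$, and $s_n\geq\min(\sigma,0)$.

For (c), let $k=\lfloor\lambda\rfloor$, and consider the first vertex $x$ of a component of $\{u_n>\lambda\}$ to topple $k+1$ times. Just before that toppling, $x$ has toppled $k$ times and each neighbour at most $k$ times. Unless $x=o$, its height is then at most $\sigma(x)<\deg(x)$.
\end{proof}

\textbf{Spanning trees and concentration.} We use four published results. Let $T$ be a uniform spanning tree of $U^*$.
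\begin{itemize}
\setlength\itemsep{0em}
\item (Merino \cite{M97}) Fix an order on the edges of $U^*$. Call $e\notin T$ \emph{active} if it is the smallest edge of the cycle that it closes in $T$. If $\zeta$ is uniform on $\Rec(U)$, then $\zeta(U)-e(U)$ has the same law as the number of active edges.
\item (Lyons \cite{L03}) One can couple $T$ and $\F$ so that $T\subseteq\F$. Indeed, their laws are the determinantal measures of nested subspaces, spanned by the stars of the vertices of $U$ and of $V$ \cite{BLPS01}.
\item (Pemantle and Peres \cite{PP14}) If a function $F$ of edge sets changes by at most $a$ when one edge is added or removed, then $\Prob(|F(T)-\E F(T)|\geq t)\le2\exp(-t^2/(8a^2|U|))$.
\item (McDiarmid \cite{McD89}) If a function $X$ of $k$ independent variables changes by at most $a$ when one variable is changed, then $\Prob(|X-\E X|\geq t)\le2\exp(-2t^2/(ka^2))$.
\end{itemize}

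\section{Sets with small boundary}\label{sec:levels}

\subsection{Choice of a level}

The two lemmas of this subsection are deterministic. They are applied with a large fixed $K\geq1$ and $n\to\infty$.

\begin{lemma}\label{lem:level}
Let $w:V\to\R$, let $F$ be a set of at most $Mn$ edges, and let $J$ be an interval of length $K^2$. Let $F_\lambda$ consist of the edges $xy\in F$ with $w(x)>\lambda\geq w(y)$. If $\sum_{xy\in F_\lambda}|w(x)-w(y)|\le4Mn$ for all $\lambda\in J$, then $|F_\lambda|\le5Mn/K$ for some $\lambda\in J$.
\end{lemma}
\begin{proof}
For every $\lambda\in J$, at most $4Mn/K$ edges of $F_\lambda$ have an increment larger than $K$. An edge with increment at most $K$ belongs to $F_\lambda$ for a set of $\lambda$ of measure at most $K$. So the number of such edges in $F_\lambda$, averaged over $\lambda\in J$, is at most $Mn/K$.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $g_1,g_2:V\to[0,\infty)$, and put $w=g_1-g_2$ and $B=\{g_1>0\}$. Assume that $|B|\le n$, that $|\partial B|\le n/K^2$, and that $(\Delta w)(U)\le3Mn$ for all $U\subseteq B$. Then there is a set $Z\subseteq B$ such that $g_2>K^2$ on $B\setminus Z$ and
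\[
(\Delta w)(Z)\geq-2K^2|\partial B|,\qquad|\partial Z|\le\frac{6Mn}K,\qquad\sum_{y\in N(Z)}|w(y)|\le15MKn.
\]
\end{lemma}
\begin{proof}
For $\lambda\in J=[-2K^2,-K^2]$, let $Z_\lambda=\{x\in B:w(x)>\lambda\}$. On $B\setminus Z_\lambda$ we have $g_2\geq g_1+K^2>K^2$. Let $F$ be the set of edges inside $B$, so that $F_\lambda\subseteq\partial Z_\lambda\subseteq F_\lambda\cup\partial B$. If $xy\in\partial Z_\lambda$ with $x\in Z_\lambda$, then
\begin{equation}\label{eq:signs}
w(x)>-2K^2\qquad\text{and}\qquad w(y)\le0.
\end{equation}
Thus $w(x)-w(y)$ is positive on $F_\lambda$, and at least $-2K^2$ on the other edges of $\partial Z_\lambda$. By \eqref{eq:flux} this gives the first inequality for every $\lambda\in J$. It also shows that the increments on $F_\lambda$ add up to at most $3Mn+2K^2|\partial B|\le4Mn$. Take $Z=Z_\lambda$ with $\lambda$ from Lemma~\ref{lem:level}, so that the second inequality holds. Finally, \eqref{eq:signs} gives $|w(y)|\le w(x)-w(y)+2K^2$. Summing over $\partial Z$ bounds the last sum by $3Mn+12MKn$.
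\end{proof}

\subsection{A sufficient condition for the F\o lner property}

\begin{proposition}\label{prop:harnack}
Suppose that there are $C_0\geq1$ and $d_w>0$ such that, for all $x\in V$ and all integers $r\geq1$,
\begin{enumerate}[label=(\roman*)]
\setlength\itemsep{0em}
\item every nonnegative function $H$ harmonic in $B(x,2r)$ satisfies $\max_{B(x,r)}H\le C_0\min_{B(x,r)}H$;
\item the mean exit time from $B(x,r)$ of simple random walk started at $x$ lies in $[C_0^{-1}r^{d_w},C_0r^{d_w}]$.
\end{enumerate}
Then $(D_n^c)$ is F\o lner for every capacity $c$.
\end{proposition}
\begin{proof}
Here constants may also depend on $C_0$ and $d_w$. Write $\varphi,\mu,D$ for $\varphi_n^c,\mu_n^c,D_n^c$. From $\mu\le2M$ we get
\begin{equation}\label{eq:onestep}
\varphi(x)\le M\varphi(y)+2M\ \text{ for }x\sim y,\qquad\varphi(o)\geq n/M-2.
\end{equation}
Let $p=\mu(\{\varphi\le2M\})/n$. By \eqref{eq:onestep}, the inner endpoint of every edge of $\partial D$ has $\varphi\le2M$, and it carries mass at least $1$. So $|\partial D|\le Mpn$, and it suffices to show that $p\to0$.

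Run a simple random walk from $o$, and at each visit to $x$ stop it with probability $\mu(x)/(\mu(x)+\deg(x)\varphi(x))$. The function $(\mu+\deg\cdot\,\varphi)/n$ solves the linear equations that determine the expected numbers of visits. It therefore equals these expected numbers, and the final position has law $\mu/n$.

Fix a small $\theta>0$ and then a large $\lambda$, and let $r=\lfloor(\theta\lambda)^{1/d_w}\rfloor$. For large $n$, \eqref{eq:onestep} gives $\varphi>\lambda$ on $B(o,2r)$. With probability at least $p$ the walk reaches $\{\varphi\le\lambda\}$. The first vertex $y$ that it visits in this set has $\varphi(y)\geq\lambda/(2M)$. On $B(y,2r)$ we have $|\Delta\varphi|\le2M$. By (ii), $\varphi$ differs there by at most $C\theta\lambda$ from the harmonic function with the same boundary values. If $\theta$ is small, then (i) yields
\[
B(y,r)\subseteq X_\lambda:=\{\lambda/C_1\le\varphi\le C_1\lambda\},\qquad C_1=4MC_0.
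\]
In this ball the stopping probability per visit is at most $C/\lambda$. So the walk from $y$ is stopped before its exit with probability at most $C\theta$. By (ii), its expected number of visits to the ball is at least $\theta\lambda/C-C\theta^2\lambda$. We fix $\theta$ so that this is a positive multiple of $\lambda$.

On the other hand, the expected total number of visits to $X_\lambda$ is at most $C\lambda|X_\lambda|/n$. Hence $pn\le C|X_\lambda|$, with $C$ independent of $\lambda$. Choose $j$ large values of $\lambda$ for which the sets $X_\lambda\subseteq D$ are disjoint. As $|D|\le n$, we obtain $p\le C/j$ for large $n$, and $j$ is arbitrary.
\end{proof}

\section{IDLA and rotor-router aggregation}\label{sec:three}

In this section we prove Theorem~\ref{thm:criterion}(a). If $(D_n)$ is F\o lner, then $|D_n|=n-o(n)$ by \eqref{eq:volume}. Since $|A_n|=|R_n|=n$, sufficiency only requires inner bounds.

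\subsection{Sufficiency}

\begin{proposition}\label{prop:rotor}
If $(D_n)$ is F\o lner, then $R_n\approx D_n$.
\end{proposition}
\begin{proof}
Let $v(x)$ be the number of departures from $x$ divided by $\deg(x)$. As in \cite{LP09}, the number of departures from $x$ along any given edge differs from $v(x)$ by less than $1$. The net number of particles leaving a finite set $U$ is therefore within $2|\partial U|$ of $(\Delta v)(U)$. With $w=\varphi_n-v$ this gives
\[
(\Delta w)(U)\le2|\partial U|-|U\setminus R_n|\qquad\text{for }U\subseteq D_n.
\]
Apply Lemma~\ref{lem:cut} with $g_1=\varphi_n$ and $g_2=v$. Then $D_n\setminus Z\subseteq\{v>0\}\subseteq R_n$, and $|Z\setminus R_n|\le12Mn/K+2K^2|\partial D_n|$. Let $n\to\infty$ and then $K\to\infty$.
\end{proof}

For IDLA we use the method of Lawler, Bramson and Griffeath \cite{LBG92}. The point to check is that it needs no regularity of the graph.

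\begin{proposition}\label{prop:idla}
If $(D_n)$ is F\o lner, then $A_n\approx D_n$ almost surely.
\end{proposition}
\begin{proof}
Fix $0<\eps<1$, and let $m=\lfloor(1-\eps)n\rfloor$ and $D=D_m$. Let $x$ be a vertex with $B(x,K)\subseteq D$, where $K$ is a positive integer. Let $g\geq0$ solve $\Delta g=\delta_x$ in $D$ with $g=0$ outside $D$. Then $g(y)/g(x)$ is the probability that a walk from $y$ hits $x$ before leaving $D$. Put $\kappa=g(D)/g(x)$.

We claim that $\kappa^2\geq K/(2M)$. Applying \eqref{eq:flux} to $B(x,k)$ for $k\le K$ shows that the sum of $g$ over the sphere of radius $k$ is at least $1/M$. So $g(D)\geq K/M$. Applying \eqref{eq:flux} to the superlevel sets of $g$ shows that $g$ changes by at most $1$ along each edge. Summing along a geodesic ray from $x$ gives $g(D)\geq g(x)^2/2$. Hence $\kappa^2\geq g(D)/2$, which proves the claim.

Let the $n$ walks continue after they settle, and let $X$ count those that hit $x$ before leaving $D$. If $x\notin A_n$, then each of these hits $x$ only after settling in $D$. At most one walk settles at each vertex. So on this event $X\le Y$, where $Y$ counts the successes among independent walks started from all vertices of $D$. Both $X$ and $Y$ are sums of independent indicators, with $\E X=ng(o)/g(x)$ and $\E Y=\kappa$. Summation by parts gives
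\[
mg(o)-g(D)=\sum_yg(y)\Delta\varphi_m(y)=\varphi_m(x)\geq0,
\]
so $\E Y\le(1-\eps)\E X$. By Chebyshev's inequality,
\[
\Prob(x\notin A_n)\le\Prob\big(X\le(1-\tfrac\eps2)\E X\big)+\Prob\big(Y\geq(1-\tfrac\eps2)\E X\big)\le\frac8{\eps^2\kappa}\le\frac{C}{\eps^2\sqrt K}.
\]
All but $M^{K}|\partial D|=o(n)$ vertices $x\in D$ satisfy $B(x,K)\subseteq D$. Letting $n\to\infty$, then $K\to\infty$, then $\eps\to0$, we get $\E|A_n\cap D_n|=n-o(n)$.

Deleting one of the $n$ walks produces a cluster of size $n-1$ contained in $A_n$. So changing one walk changes $|A_n\cap D_n|$ by at most $1$. McDiarmid's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\subsection{Necessity}

\begin{proposition}\label{prop:necessary}
If $A_n\approx D_n$ almost surely, then $(D_n)$ is F\o lner.
\end{proposition}
\begin{proof}
By bounded convergence, $\E|A_n\triangle D_n|=o(n)$. Fix $0<\eps<1$ and let $m=\lfloor(1-\eps)n\rfloor$. Given $A_k$, let $p_k(x)$ be the probability that a walk from $o$ visits $x$ no later than its exit time from $A_k$. This is nondecreasing in $k$. For $x\notin A_k$ it is the probability that the next particle settles at $x$. Consequently
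\[
\Prob\big(x\in A_m,\ p_m(x)<\eps/n\big)\le\sum_{k<m}\Prob\big(x\in A_{k+1}\setminus A_k,\ p_k(x)<\eps/n\big)\le\eps.
\]
If $x\in A_m$, $p_m(x)\geq\eps/n$ and $y\sim x$, then $p_m(y)\geq\eps/(Mn)$. In that case $y\in A_n$ with conditional probability at least $q=1-e^{-\eps^2/M}$. Thus $\Prob(y\in A_n)\geq q\,(\Prob(x\in A_m)-\eps)$ for every edge $xy$. Summing over the edges of $\partial D_n$, with $x\in D_n$, gives
\[
M\,\E|A_n\setminus D_n|\geq q\big((1-\eps)|\partial D_n|-M\,\E|D_n\setminus A_m|\big).
\]
The left side is $o(n)$, and $\E|D_n\setminus A_m|\le\eps n+o(n)$. So $\limsup|\partial D_n|/n\le M\eps/(1-\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(a)]
Combine Propositions~\ref{prop:rotor}, \ref{prop:idla} and~\ref{prop:necessary}.
\end{proof}

\section{The mass of recurrent configurations}\label{sec:mass}

The aim of this section is Proposition~\ref{prop:mass}, which gives the mass absorbed by the sets of Section~\ref{sec:levels}. These sets depend on the background, so we need estimates strong enough to hold for all candidates at once.

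\subsection{Concentration in finite volume}

For finite $U$, put
\[
\rho(U)=e(U)+\tfrac12\big(\xi(U)-|U|\big).
\]

\begin{lemma}\label{lem:concentration}
For every $\alpha>0$ there are $\beta,\gamma>0$, depending only on $\alpha$ and $M$, with the following property. If $|U|\le n$ and $|\partial U|\le\beta n$, and if $\zeta$ is uniform on $\Rec(U)$, then
\[
\Prob\big(|\zeta(U)-\rho(U)|>\alpha n\big)\le6e^{-\gamma n}.
\]
\end{lemma}
\begin{proof}
Fix an integer $L\geq8M/\alpha$, and write $C_L$ for constants depending on $L$ and $M$. Let $T$ be a uniform spanning tree of $U^*$. Order the edges by i.i.d.\ uniform labels, independent of $T$. Merino's theorem holds for every order, so $\zeta(U)-e(U)$ has the law of the number $\mathcal A$ of active edges.

Call an edge \emph{interior} if both its endpoints are at distance greater than $L$ from $V\setminus U$. All but $C_L|\partial U|$ edges of $U^*$ are interior. Let $e\notin T$ be interior. If the cycle closed by $e$ has length at most $L$, call $e$ \emph{short} and let $\pi_e$ be that cycle. Otherwise call $e$ \emph{long}, and let $\pi_e$ consist of the first $L$ edges of the cycle, starting with $e$ in a direction fixed in advance. In both cases $\pi_e$ stays within distance $L$ of $e$. Let $X$ and $Y$ be the numbers of short and of long edges $e$ that have the smallest label on $\pi_e$. Then
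\[
X\le\mathcal A\le X+Y+C_L|\partial U|.
\]
Moreover $\E[Y\mid T]\le Mn/L\le\alpha n/8$ and $\E[X\mid T]=F(T)$, where
\[
F(\omega)=\sum_{e\text{ interior}}\ \sum_{\substack{\text{cycles }\pi\ni e\\|\pi|\le L}}\frac{\mathbf 1\{\pi\setminus\{e\}\subseteq\omega\}}{|\pi|}.
\]
Given $T$, changing one label changes $X$ and $Y$ by at most $C_L$. Adding or removing one edge changes $F$ by at most $C_L$. We apply McDiarmid's inequality to $X$ and $Y$, and that of Pemantle and Peres to $F$. Outside an event of probability $6e^{-\gamma n}$, this gives
\[
|X-F(T)|\le\alpha n/8,\qquad Y\le\alpha n/4,\qquad|F(T)-\E F(T)|\le\alpha n/8.
\]

It remains to identify $\E F(T)$. The function $F$ depends only on edges inside $U$. The tree $T$ contains at least $|U|-|\partial U|$ such edges, and $\F$ contains at most $|U|$. In a coupling with $T\subseteq\F$, the two therefore differ in at most $|\partial U|$ edges inside $U$. So $|\E F(T)-\E F(\F)|\le C_L|\partial U|$. Finally, $F(\F)$ is the sum of $1/\ell(e)$ over the interior edges with $\ell(e)\le L$. By \eqref{eq:xi},
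\[
\big|\E F(\F)-\tfrac12(\xi(U)-|U|)\big|\le Mn/L+C_L|\partial U|.
\]
The errors add up to at most $5\alpha n/8+C_L\beta n$, which is less than $\alpha n$ for small $\beta$.
\end{proof}

\subsection{Comparison with the infinite volume limit}

We write $\binom a{\le k}=\sum_{j\le k}\binom aj$, and recall that $\binom a{\le k}\le(ea/k)^k$ for $1\le k\le a$.

\begin{lemma}\label{lem:density}
For every finite $U$ and every $\zeta\in\Rec(U)$,
\[
\nu(\eta|_U=\zeta)\le\frac{2^{|\partial U|}}{|\Rec(U)|}\binom{|U|}{\le|\partial U|}.
\]
\end{lemma}
\begin{proof}
Let $\tau$ be the product, over the connected components $W$ of $U$, of the number of spanning trees of the subgraph induced on $W$. We first show that $\nu(\eta|_U=\zeta)\le1/\tau$. It suffices to prove the following for finite $V'\supseteq U$: every $\eta\in\Rec(V')$ agrees outside $U$ with at least $\tau$ elements of $\Rec(V')$.

Fix a burning order for $\eta$, and let $y_W$ be the first vertex of $W$ in this order. Choose for each $W$ a recurrent configuration $\zeta_W$ of the induced graph on $W$ with sink $y_W$. There are $\tau$ such choices. Replace $\eta$ on $W$ by
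\[
\tilde\eta(y_W)=\deg(y_W)-1,\qquad\tilde\eta(x)=\zeta_W(x)+\deg(x)-\deg_W(x)\quad\text{for }x\neq y_W.
\]
Modify the order by moving the rest of $W$ to directly after $y_W$, arranged in a burning order of $\zeta_W$. Neither the vertices outside $U$ nor the vertices $y_W$ gain later neighbours. Every other $x\in W$ has at most $\tilde\eta(x)$ later neighbours. So $\tilde\eta$ is recurrent, as required.

Next, a spanning tree of $U^*$ consists of a subset of $\partial U$ and a spanning forest of $U$ with at most $|\partial U|$ components. This forest can be obtained by deleting at most $|\partial U|$ edges from one of the $\tau$ maximal forests. Hence $|\Rec(U)|\le2^{|\partial U|}\binom{|U|}{\le|\partial U|}\tau$.
\end{proof}

\subsection{The absorbed mass}

Fix an admissible background $\sigma$, a capacity $c$, and positive integers $K$ and $n$. We call $U$ \emph{$K$-regular} if there is a connected set $B$ with
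\[
U\cup\{o\}\subseteq B,\qquad|B|\le n,\qquad|\partial B|\le6Mn/K,\qquad|\partial U|\le6Mn/K.
\]
We call $U$ \emph{$K$-tame} if it is $K$-regular and
\begin{equation}\label{eq:tame}
\sum_{y\in N(U)}|u_n(y)-f(y)|\le15MKn,
\end{equation}
either for $f=0$ or for $f=\frac nm\varphi_m^c$ with some integer $1\le m\le2n$. Regularity is a deterministic property, whereas tameness depends on the odometer.

\begin{proposition}\label{prop:mass}
Let $\eta,\sigma,c$ be as in Theorem~\ref{thm:main}. For every $\alpha>0$ and all sufficiently large $K$, almost surely the following hold for all large $n$:
\begin{align}
|\eta(U)-\rho(U)|&\le\alpha n&&\text{for every $K$-regular }U,\label{eq:etamass}\\
(s_n-\sigma)(U)&\le c(U)+\alpha n&&\text{for every $K$-tame }U,\label{eq:upper}\\
(s_n-\sigma)(U)&\geq c(U)-\alpha n&&\text{for every $K$-tame }U\subseteq S_n^\sigma.\label{eq:lower}
\end{align}
\end{proposition}
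\begin{proof}
Take $\beta,\gamma$ from Lemma~\ref{lem:concentration} for $\alpha/3$. Assume that $6M/K\le\min(\beta,\alpha/3)$, and put $k=\lfloor6Mn/K\rfloor$. A \emph{datum} is a pair $(U,b)$, where $U$ is $K$-regular and $b:N(U)\to\Z$ satisfies \eqref{eq:tame} in place of $u_n$ for one of the allowed functions $f$. The set of data is deterministic, and every regular set occurs in it, with $b=0$.

We first count the data. Explore $B$ from $o$, testing in a fixed order the vertices adjacent to the part found so far. There are at most $n+k$ tests, of which at most $k$ fail, and the positions of the failures determine $B$. This gives at most $\binom{n+k}{\le k}$ sets $B$. Since $B$ is connected, $U$ is determined by the edges of $\partial U$ inside $B$ and by whether $o\in U$. This gives at most $2\binom{Mn}{\le k}$ sets $U$. There are $2n+1$ functions $f$. Finally, $b-\lfloor f\rfloor$ is an integer vector with at most $k$ entries and $\ell^1$-norm at most $21MKn$, which leaves at most $2^k\binom{21MKn+k}k$ possibilities. For large $n$, the number of data is thus at most $\exp(Cn\log K/K)$.

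Fix a datum $(U,b)$. Let $\eta^*\in\Rec(U)$ be the recurrent configuration equivalent to
\[
x\mapsto h(x)-\eta(x)+n\delta_o(x)+\sum_{y\in N(U),\ y\sim x}b(y).
\]
The map $\eta|_U\mapsto\eta^*$ is a permutation of $\Rec(U)$, because it is negation followed by a translation in the sandpile group. Call the datum \emph{bad} if $\eta(U)$ or $\eta^*(U)$ differs from $\rho(U)$ by more than $\alpha n/3$. If $\eta|_U$ were uniform, this would have probability at most $12e^{-\gamma n}$. By Lemma~\ref{lem:density}, its probability under $\nu$ is larger by a factor of at most $\exp(Cn\log K/K)$. As $\gamma$ does not depend on $K$, for large $K$ the probability that some datum is bad is at most $12e^{-\gamma n/2}$. Almost surely, no datum is bad for large $n$. This proves \eqref{eq:etamass}.

Now let $U$ be $K$-tame, and take $b=u_n|_{N(U)}$. Then $(U,b)$ is a datum, and $s_n|_U$ is equivalent to $\eta^*$. Lemma~\ref{lem:maxmass} gives $s_n(U)\le\eta^*(U)$. If $U\subseteq S_n^\sigma$, then equality holds by Lemma~\ref{lem:toppled}(a). Moreover, $\eta^*(U)-\sigma(U)=\eta^*(U)+\eta(U)-h(U)$ is within $2\alpha n/3$ of
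\[
2\rho(U)-h(U)=\deg(U)-|\partial U|+\xi(U)-|U|-h(U)=c(U)-|\partial U|.
\]
Since $|\partial U|\le\alpha n/3$, both \eqref{eq:upper} and \eqref{eq:lower} follow.
\end{proof}

\section{Single-source limit shape}\label{sec:shape}

We say that an admissible background $\sigma$ \emph{absorbs at rate $c$} if the following holds for every $\alpha>0$, all large $K$, and then all large $n$: inequality \eqref{eq:upper} holds for all $K$-tame $U\subseteq D_n^c$, and inequality \eqref{eq:lower} holds for all $K$-tame $U\subseteq S_n^\sigma$.

In the next two subsections we assume that $\sigma$ absorbs at rate $c$ and that $(D_n^c)$ is F\o lner. The arguments are deterministic. We fix $0<\eps<1/4$, take $\alpha=\eps^2$, and fix a large $K\geq5M/\eps$.

\subsection{Inner bound}

\begin{proposition}\label{prop:inner}
For all large $n$ there is a set $I\subseteq D_n^c$ such that $c(I)\geq(1-4\eps)n$ and $u_n>K^2$ on $I$.
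\end{proposition}
\begin{proof}
Let $m=\lfloor(1-\eps)n\rfloor$, $f=\frac nm\varphi_m^c$ and $w=f-u_n$. The sources at $o$ cancel, so on $D_m^c$ we have
\[
\Delta w=s_n-\sigma-\tfrac nm\,c\le s_n-\sigma-(1+\eps)c\le2M.
\]
For large $n$, Lemma~\ref{lem:cut} applies with $g_1=f$, $g_2=u_n$ and $B=D_m^c$. The resulting set $Z$ is $K$-tame. Combining the lemma with \eqref{eq:upper}, we get
\[
-2K^2|\partial D_m^c|\le(\Delta w)(Z)\le\eps^2n-\eps\,c(Z).
\]
The left side is $o(n)$, so $c(Z)\le2\eps n$ for large $n$. By \eqref{eq:volume}, the set $I=D_m^c\setminus Z$ has the required properties.
\end{proof}

\subsection{Outer bound}

\begin{proposition}\label{prop:outer}
For all large $n$ we have $|S_n^\sigma\setminus I|\le6\eps n$. Consequently $S_n^\sigma\approx D_n^c$.
\end{proposition}
\begin{proof}
Write $S=S_n^\sigma$, and let $P_\lambda=\{u_n>\lambda\}$ for $\lambda\in[0,K^2]$. By Lemma~\ref{lem:toppled}, $|S|\le n$ and $(\Delta u_n)(P_\lambda)\le n+Mn$. Apply Lemma~\ref{lem:level} to $u_n$ and the edges that meet $S$. It gives a level for which $P=P_\lambda$ satisfies $|\partial P|\le5Mn/K\le\eps n$.

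The set $P$ contains $I$. By Lemma~\ref{lem:toppled}(c) it is connected and contains $o$. Since $u_n\le K^2$ on $N(P)$, it is $K$-tame with $f=0$. We now count all particles, using \eqref{eq:lower} on $P$ and Lemma~\ref{lem:toppled}(b) elsewhere:
\begin{align*}
n&=(s_n-\sigma)(P)+(s_n-\sigma)(S\setminus P)+(s_n-\sigma)(V\setminus S)\\
&\geq\big(c(P)-\eps^2n\big)+\big(|S\setminus P|-|\partial S|-|\partial P|\big)+|\partial S|.
\end{align*}
Hence $c(P)+|S\setminus P|\le(1+2\eps)n$. Subtracting $c(I)\geq(1-4\eps)n$ and using $c\geq1$ gives $|S\setminus I|\le6\eps n$. Also $|D_n^c\setminus I|\le4\eps n$ by \eqref{eq:volume}. So $|S\triangle D_n^c|\le10\eps n$ for large $n$, and $\eps$ is arbitrary.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(b)]
Suppose that $(D_n)$ is F\o lner and that $e(D_n)=n+o(n)$. By part (a) and Proposition~\ref{prop:outer}, it suffices to show that the empty background absorbs at rate $1$. Inequality \eqref{eq:lower} follows from Lemma~\ref{lem:toppled}(b). For $U\subseteq D_n$, the number $e(U)-|U|$ is at most the number of independent cycles of $D_n$, which is $e(D_n)-|D_n|+1=o(n)$. So
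\[
s_n(U)\le\deg(U)-|U|=2e(U)+|\partial U|-|U|\le|U|+|\partial U|+o(n),
\]
which gives \eqref{eq:upper}.

Conversely, suppose that the four models agree. Then $(D_n)$ is F\o lner by part (a), so $e(D_n)\geq|D_n|-1=n-o(n)$. By Lemma~\ref{lem:toppled}(a), $e(S_n)\le s_n(S_n)\le n$. As $S_n\approx D_n$, we get $e(D_n)\le n+o(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work on the almost sure event on which Proposition~\ref{prop:mass} holds for all rational $\alpha$ and all large $K$. There $\sigma$ absorbs at rate $c$, so (a) follows from Proposition~\ref{prop:outer}.

For (b), suppose that $(S_n^\sigma)$ is F\o lner for some outcome in this event. We show that $(D_m^c)$ is F\o lner, by exchanging the roles of the two odometers. Fix $0<\eps<1/4$, $\alpha=\eps^2$ and a large $K$. For large $m$, let $n=\lfloor(1-\eps)m\rfloor$, $S=S_n^\sigma$, $f=\frac nm\varphi_m^c$ and $w=u_n-f$. Then
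\[
\Delta w=\tfrac nm\,\mu_m^c-(s_n-\sigma)\le(1-\eps)c-(s_n-\sigma)\le3M.
\]
Lemma~\ref{lem:cut}, with $g_1=u_n$ and $g_2=f$, gives a $K$-tame set $Z\subseteq S$ with $S\setminus Z\subseteq D_m^c$. By \eqref{eq:lower},
\[
-2K^2|\partial S|\le(\Delta w)(Z)\le\eps^2n-\eps\,c(Z),
\]
so $c(Z)\le2\eps n$ for large $m$. The set $S$ is itself $K$-tame, with $f=0$. Hence \eqref{eq:upper} gives
\[
c(S)\geq(s_n-\sigma)(S)-\eps^2n\geq n-2M|\partial S|-\eps^2n.
\]
Together with $c(D_m^c)\le m$, this shows that $|S\triangle D_m^c|\le C\eps m$. Therefore $\limsup|\partial D_m^c|/m\le C\eps$, and $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) By Theorem~\ref{thm:criterion}(a), each of the two statements implies that $(D_n)$ is F\o lner, so we assume this. Then $|\partial D_t|=o(|D_t|)$ as $t\to\infty$. The sets $S_n^\sigma$ and $D_n^\xi$ have at most $n$ elements. If either sequence is $\approx D_{m_n}$, it is therefore F\o lner, and Theorem~\ref{thm:main} gives $S_n^\sigma\approx D_n^\xi$ almost surely. This proves the equivalence. On a vertex-transitive graph $\xi$ is constant, because the law of $\F$ is invariant under automorphisms, and then $D_n^\xi=D_{n/\xi}$.

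(b) On $\Z^d$, the set $D_t$ lies between two balls whose radii are within a constant of the radius of $\mathcal B(t)$ \cite[Theorem~1.3]{LP09}. So $S_n^\sigma\approx\mathcal B(n/\xi)$ by (a). By Lemma~\ref{lem:concentration}, the mean height of a uniform recurrent configuration on a large box tends to $d+(\xi-1)/2$. By \cite{LP14} it tends to $d+(\xi_d-1)/2$, so $\xi=\xi_d$. The value $\xi_2=5/4$ was proved in \cite{PPR11,KW15}.

(c) Consider the abelian sandpile on the graph with leaves. A leaf topples as soon as it receives a particle, and so returns it. Thus $x\in\Z^2$ topples at height $4+\eta(x)$, with a net loss of four particles. This is the sandpile on $\Z^2$ with background $-\eta$. Theorem~\ref{thm:main} with $h=0$ has $c=5/4+3=17/4$, and gives $S_n\approx\widehat{\mathcal B}(4n/17)$.

Next let $v$ be the restriction to $\Z^2$ of the divisible odometer of mass $n$ on the graph with leaves. For the Laplacian of $\Z^2$ we have $n\delta_o-\Delta v\le1+\eta$, since the left side is the final mass at a vertex and its leaves. Fix $0<\eps<1/4$, and put $m=\lfloor(1-\eps)n\rfloor$, $c\equiv25/8$ and $\alpha=\eps^2$. On $\Z^2$ we have $|U|+\rho(U)=c(U)-|\partial U|/2$. Apply Lemma~\ref{lem:cut} on $\Z^2$ with $g_1=\frac nm\varphi_m^c$ and $g_2=v$. The set $Z$ is $K$-regular, so \eqref{eq:etamass} gives
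\[
-2K^2|\partial D_m^c|\le(1+\eta)(Z)-(1+\eps)c(Z)\le\eps^2n-\eps\,c(Z).
\]
Hence $|Z|\le2\eps n$ for large $n$. On $D_m^c\setminus Z$ we have $v>1$, so these vertices and their leaves all topple. By \eqref{eq:etamass} applied to $D_m^c$, they number at least $(1-C\eps)n$, while at most $n$ vertices topple in total. It follows that $D_n\approx\widehat{\mathcal B}(8n/25)$. This sequence is F\o lner, and Theorem~\ref{thm:criterion}(a) gives the claims for $A_n$ and $R_n$.
\end{proof}

\section{Concluding remarks and open questions}

\textbf{The empty background.} The proof of Proposition~\ref{prop:mass} uses the randomness of the background only to show that the recurrent configurations selected by the boundary data have typical mass. For a fixed background this can fail, since exceptional classes exist in the sandpile group. Corollary~\ref{cor:main}(c) and the result of \cite{K26} suggest that a criterion for the empty background, up to a change of mass, has to involve arithmetic information about the Laplacian.

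\begin{question}
For which graphs does the empty background absorb at a constant rate, in the sense of Section~\ref{sec:shape}?
\end{question}

\textbf{Cayley graphs.} On a Cayley graph, universality for the uniform superstable background is equivalent to the F\o lner property of $(D_n)$. This property holds for groups of polynomial growth, and it fails for nonamenable groups.

\begin{question}
Is $(D_n)$ F\o lner exactly when every bounded harmonic function on the Cayley graph is constant?
\end{question}

\textbf{Fluctuations.} Our estimates give no useful rate of convergence. On $\Z^d$, the uniform superstable background provides an abelian sandpile with an explicit limit shape, against which fluctuations can be measured.

\begin{question}
What is the order of the largest deviation of $S_n^\sigma$ from the ball in Corollary~\ref{cor:main}(b)?
\end{question}

\end{document}
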